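\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{question}{Question}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bfC}{\mathbf C}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bV}{\mathbb V}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\calO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\calX}{\mathcal X}
\newcommand{\calH}{\mathcal H}
\newcommand{\frakd}{\mathfrak d}
\newcommand{\frakh}{\mathfrak h}
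\newcommand{\frakt}{\mathfrak t}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\rH}{\mathrm H}
\newcommand{\EEnd}{\underline{\operatorname{End}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\KS}{\operatorname{KS}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\proet}{\mathrm{pro\acute et}}

\begin{document}

\title[Lift-independence and a non-abelian Sen theorem]{Lift-independence and a non-abelian Sen theorem in the $p$-adic Simpson correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Higgs bundle of a $\Qp$-local system $L$ on a smooth projective $p$-adic variety $X$ depends on a lifting of $X$ to $B_{\dR}^+/\xi^2$. We show that this dependence computes monodromy. When $X$ is a fiber of a family, the fundamental groups of arbitrarily small polydiscs in the base act on the local systems on $X$, and we obtain the following.
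\begin{itemize}
\item The tangent space to the orbit of $L$ is the $\Qp$-hull of the variations of its Higgs bundle with the lifting, taken in the Kodaira--Spencer directions on the nearby fibers.
\item A semisimple $L$ on a generic curve is lift-independent exactly when it extends to the universal deformation of the curve over a polydisc.
\item A Gauss--Manin local system on a fiber has finite orbit under the topological fundamental group of the base exactly when, for one prime $p$, it is lift-independent in the Kodaira--Spencer directions on all nearby fibers.
\end{itemize}
The proofs rest on an analogue of Sen's Lie algebra theorem for nonlinear actions.
\end{abstract}

\keywords{$p$-adic Simpson correspondence; lift-independence; geometric Sen theory; isomonodromy; theorem of the fixed part}
\subjclass[2020]{14G22, 14F35, 14D07, 11F80}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

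\section{Introduction}

Let $\bfC$ be a complete algebraically closed extension of $\Qp$, and write $B_2=B_{\dR}^+/\xi^2$. We trivialize all Tate twists and choose an exponential for $\bfC$.

\begin{theorem}[Faltings \cite{Fal05}, Heuer \cite{Heu25}]
Let $X$ be a smooth proper rigid space over $\bfC$. Each flat $B_2$-lifting $\widetilde X$ of $X$ determines an equivalence $S_{\widetilde X}$ from Higgs bundles on $X$ to vector bundles on $X_{\proet}$.
\end{theorem}

The liftings form a torsor under $\rH^1(X,T_X)$. Pan and Yu \cite{PY1} call a Higgs bundle $(E,\theta)$ \emph{lift-independent} if the isomorphism class of $S_{\widetilde X}(E,\theta)$ is the same for all $\widetilde X$. They related this property to the map
\[
\rH^1(\theta):\rH^1(X,T_X)\longrightarrow \rH^1(X,\EEnd(E,\theta)),
\]
and recently proved the following criterion.

\begin{theorem}[{\cite[Theorem 1.4]{PY2}}]\label{thm:PY}
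A Higgs bundle is lift-independent if and only if $\rH^1(\theta)=0$.
\end{theorem}

Over the complex numbers, the same map decides whether the Higgs bundle of a fixed local system varies holomorphically when the curve is deformed \cite{HSZ}. Whether there is an intrinsic connection between these two facts is left open in \cite[Remark 1.5]{PY2}. We divide the problem in two.

\begin{question}\label{q:1}
Does the dependence on the lifting govern the behavior of a $p$-adic local system when $X$ moves in a family?
\end{question}

\begin{question}\label{q:2}
If a local system has both a complex and a $p$-adic realization, what does lift-independence of the second say about the first?
\end{question}

We answer Question \ref{q:1} for all $\Qp$-local systems, in every rank and dimension and with no smallness assumption. We answer Question \ref{q:2} for Gauss--Manin local systems.

\subsection{Main results}

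Let $f:\calX\to S$ be a smooth projective morphism with connected fibers between smooth connected varieties over $\bfC$. Fix $s\in S(\bfC)$, put $X=\calX_s$, and let $L$ be a $\Qp$-local system on $X$, with monodromy representation $\rho$. The Higgs field of $L\otimes\hO$ defines a \emph{variation map}
\[
\var_L:\rH^1(X,T_X)\longrightarrow \rH^1_{\et}(X,\EEnd L)\otimes_{\Qp}\bfC,
\]
which is $\rH^1(\theta)$ followed by an injection (Lemma \ref{lem:var}). We say that $L$ is \emph{lift-independent along} a subspace of $\rH^1(X,T_X)$ if $\var_L$ kills that subspace. For the whole space, this is lift-independence of the Higgs bundle of $L$, by Theorem \ref{thm:PY}.

Let $D_r$ be the closed polydisc of radius $r$ around $s$, and put $\Pi_r=\pi_1(D_r,s)$. A $p$-adic polydisc is far from simply connected, and $\Pi_r$ can move $L$ however small $r$ is. We will see that the orbit of $\rho$ under $\Pi_r$ and under conjugation by matrices close to $1$ is a $p$-adic analytic manifold. For small $r$, its tangent space modulo coboundaries is a $\Qp$-subspace
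\[
\frakt(L)\subset \rH^1_{\et}(X,\EEnd L)
\]
that does not depend on $r$. We call it the \emph{tangent space of the local monodromy orbit}.

An \'etale path $\gamma$ in $D_r$ from $s$ to a $\bfC$-point $s_\gamma$ transports $L$ to a local system $L_\gamma$ on $\calX_{s_\gamma}$, and identifies the groups $\rH^1_{\et}$ of $\EEnd L$ and of $\EEnd L_\gamma$. Let $\KS:T_{s_\gamma}S\to\rH^1(\calX_{s_\gamma},T)$ be the Kodaira--Spencer map, and put
\[
\mathrm{Var}(\gamma)=\var_{L_\gamma}\bigl(\KS(T_{s_\gamma}S)\bigr)\subset \rH^1_{\et}(X,\EEnd L)\otimes\bfC .
\]
The \emph{hull} of a subset of this space is the smallest $\Qp$-subspace of $\rH^1_{\et}(X,\EEnd L)$ whose $\bfC$-span contains it.

\begin{theorem}[= Theorem \ref{thm:main}]\label{intro:main}
For all sufficiently small $r$,
\[
\frakt(L)=\hull\Bigl(\bigcup_{\gamma\text{ a path in }D_r}\mathrm{Var}(\gamma)\Bigr).
\]
\end{theorem}

The case in which both sides vanish is a local $p$-adic theorem of the fixed part. It shows that lift-independence is the $p$-adic counterpart of holomorphic isomonodromy.

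\begin{theorem}[= Theorem \ref{thm:fixed}]\label{intro:fixed}
The following conditions are equivalent.
\begin{enumerate}
\item For some $r$ and every path $\gamma$ in $D_r$, the local system $L_\gamma$ is lift-independent along the image of the Kodaira--Spencer map.
\item For some $r$, the group $\Pi_r$ fixes the isomorphism class of $L$.
\end{enumerate}
If $L$ is semisimple, they hold if and only if $L$ extends to a $\Qp$-local system on $f^{-1}(D_r)$ for some $r$.
\end{theorem}

At a point that is generic in the valuation-theoretic sense of Definition \ref{def:generic}, a single Higgs bundle determines $\frakt(L)$. Such points exist once the residue field of $\bfC$ has large enough transcendence degree.

\begin{theorem}[see Theorem \ref{thm:generic}]\label{intro:generic}
If $s$ is generic, then $\frakt(L)=\hull\bigl(\var_L(\KS(T_sS))\bigr)$. In particular, a semisimple $\Qp$-local system on a generic curve of genus $g\geqslant2$ has a lift-independent Higgs bundle if and only if it extends to the universal deformation of the curve over a polydisc.
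\end{theorem}

Theorem \ref{intro:fixed}, combined with results of Liu--Zhu \cite{LZ} and Esnault--Kerz \cite{EK}, gives a global answer to Question \ref{q:2}.

\begin{theorem}[= Theorem \ref{thm:global}]\label{intro:global}
Suppose that $f$ and $s$ are defined over a finitely generated field $k\subset\bC$, and let $H=R^ih_*\bQ$ for a smooth projective $k$-morphism $h:Y\to\calX_s$. Fix one prime $p$ and an embedding of $k$ into a finite extension of $\Qp$. The following conditions are equivalent.
\begin{enumerate}
\item The $p$-adic realization of $H$ satisfies condition \textup{(1)} of Theorem \ref{intro:fixed}.
\item $H$ extends to a polarized variation of Hodge structure above a complex neighborhood of $s$.
\item The orbit of $H$ under $\pi_1(S(\bC),s)$ is finite.
\end{enumerate}
In particular, condition \textup{(1)} depends neither on $p$ nor on the embedding.
\end{theorem}

\begin{example}
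Some hypothesis on the local system is needed for finiteness of the orbit. Let $X$ be a curve of genus $g\geqslant 2$ with good ordinary reduction, and let $L$ be a character of infinite order of the fundamental group of the special fiber. Then $L$ extends over the residue polydisc in the moduli space, but its orbit under the mapping class group is infinite.
\end{example}

The proof of Theorem \ref{intro:main} starts from the action of $\Pi_r$ on the ring of functions on a neighborhood of $\rho$ in the representation variety. The geometric Sen operator of this Banach representation is a family of vector fields, and their values at $\rho$ are the classes in $\mathrm{Var}(\gamma)$ (Proposition \ref{prop:formula}). One inclusion in Theorem \ref{intro:main} follows directly. For the other, we show that the $\Qp$-components of these vector fields span an integrable distribution on the orbit. Its first integrals form a Banach representation with zero Sen operator. The following theorem then applies.

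\begin{theorem}[= Theorem \ref{thm:disc}]\label{intro:disc}
A norm-continuous $\Qp$-Banach representation of the fundamental group of a polydisc whose Sen operator is zero becomes trivial on a smaller polydisc.
\end{theorem}

\begin{remark}
The model for Theorem \ref{intro:main} is Sen's theorem \cite{Sen}: the Lie algebra of the image of inertia in a $p$-adic Galois representation is the hull of the Sen operator. Ohkubo \cite{Ohk} extended it to imperfect residue fields. He \cite{He} and Qiu--Yu \cite{QY} relate Sen operators to $p$-adic Lie towers over varieties, and Shimizu \cite{Shi} proved a monodromy theorem for de Rham local systems near a classical point. All of these results concern $p$-adic Lie groups, whereas the image of $\Pi_r$ in the automorphisms of a representation variety is not assumed to be one. We use the Sen operator of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}, and the interpolation of iterates by $p$-adic flows as in \cite{Poo}.

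Proposition \ref{prop:formula} is a $p$-adic counterpart of the formula of Hu--Sun--Zuo \cite{HSZ}. The equivalence of (2) and (3) in Theorem \ref{intro:global} is due to Esnault--Kerz \cite{EK}, following Jost--Zuo and Katzarkov--Pantev. Lam--Litt \cite{LL} obtain finite monodromy on integral characters from a different hypothesis, the vanishing of the $p$-curvature of the whole isomonodromy foliation for infinitely many $p$.
\end{remark}

\begin{remark}
Coefficients in a finite extension of $\Qp$ are covered by restriction of scalars. The $\Qp$-structure is essential to our method. We make no claim about arbitrary $\bfC$-local systems, or about Faltings' conjecture on the essential image of representations.
\end{remark}

\subsection{Structure of the paper}

Section \ref{sec:disc} recalls the geometric Sen operator and proves Theorem \ref{intro:disc}. Section \ref{sec:nonlinear} deduces a Sen theorem for actions on affinoid spaces over $\Qp$. Section \ref{sec:family} applies it to representation varieties and proves Theorems \ref{intro:main}, \ref{intro:fixed} and \ref{intro:generic}. The comparison with complex geometry is in Section \ref{sec:global}.

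\section*{Notations and Conventions}

The fundamental group of a connected variety or rigid space classifies its finite \'etale covers. A $\Qp$-local system is a continuous finite-dimensional representation of this group. For a pointed connected rigid space $Y$, we write $\widetilde Y$ for its universal pro-finite-\'etale cover (liftings to $B_2$ will no longer need a symbol). A \emph{path} is an element $\gamma\in\widetilde Y(\bfC)$, that is, an \'etale path from the base point to a $\bfC$-point of $Y$.

A \emph{lattice} in a $\Qp$-Banach space $V$ is an open bounded $\Zp$-submodule, and $V_\bfC=V\hot_{\Qp}\bfC$. We write $\bD(r)$ for the closed polydisc over $\bfC$ with coordinates $z_1,\dots,z_d$, radius $r\in|\bfC^\times|$ and base point $0$, and we put $\bD=\bD(1)$. A finite \'etale cover splits near any $\bfC$-point. Hence:
\begin{equation}\tag{$*$}\label{eq:split}
\text{every open subgroup of $\pi_1(\bD)$ contains the image of $\pi_1(\bD(r))$ for small $r$.}
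\end{equation}

\section{Banach Representations with Zero Sen Operator Are Locally Trivial}\label{sec:disc}

We first collect the properties of the Sen operator that will be used. We then prove Theorem \ref{intro:disc} by comparing matrix coefficients with Kummer classes.

\subsection{Recollection of the geometric Sen operator}

Let $Y$ be a pointed connected smooth rigid space over $\bfC$.

\begin{definition}
Let $V$ be a $\Qp$-Banach space with a continuous linear action of $\pi_1(Y)$.
\begin{enumerate}
\item A lattice $V^+$ is \emph{small} if $(g-1)V^+\subset pV^+$ for all $g\in\pi_1(Y)$.
\item $V$ is \emph{potentially small} if it has a lattice that is small for an open subgroup.
\item $V$ is \emph{norm-continuous} if it has a lattice $V^+$ such that, for each $n$, we have $(g-1)V^+\subset p^nV^+$ for all $g$ in an open subgroup.
\end{enumerate}
\end{definition}

Properties (2) and (3) pass to closed subrepresentations and to completed tensor products. If $V$ is potentially small, the pro-\'etale sheaf $V\hot\hO$ is a relative locally analytic ON Banach sheaf in the sense of \cite[Definition 1.0.1]{RC}.

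\begin{theorem}[{\cite[Theorem 1.0.3 and its proof]{RC}}]\label{thm:RC}
For potentially small $V$ there is a continuous $\hO$-linear map
\[
\theta_V:V\hot\hO\longrightarrow (V\hot\hO)\otimes_{\calO_Y}\Omega^1_Y .
\]
It is functorial in the sheaf $V\hot\hO$ and compatible with pullback along morphisms of smooth rigid spaces. \'Etale locally, choose a toric chart $T_1,\dots,T_d$, with perfectoid tower of group $\Gamma=\Zp^d$. The sections of $V\hot\hO$ on this tower are topologically generated over $\hO$ by their $\Gamma$-locally analytic vectors. On these vectors $\theta_V=\sum_i\nabla_i\otimes \mathrm d\log T_i$, where $\nabla_1,\dots,\nabla_d$ is the standard basis of the Lie algebra of $\Gamma$.
\end{theorem}

Given a path $\gamma$ and a tangent vector $v$ at its endpoint, take the fiber of $\theta_V(v)$ and transport it back along $\gamma$. This gives a bounded $\bfC$-linear operator $\theta_V(\gamma,v)$ on $V_\bfC$. It is also defined when only an open subgroup of $\pi_1(Y)$ acts on $V$, by working on the corresponding cover. We will use the following properties.
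\begin{enumerate}
\item[(S1)] The operators $\theta_V(\gamma,v)$ commute with continuous equivariant linear maps, and $\theta_V(\gamma g,v)=g^{-1}\theta_V(\gamma,v)g$ for $g\in\pi_1(Y)$.
\item[(S2)] $\theta_{V\hot W}=\theta_V\otimes1+1\otimes\theta_W$, and $\theta_V$ commutes with extension of the field $\bfC$.
\item[(S3)] Let $F$ be a function on $Y$ with $|F|=1$, and let $\kappa_F:\pi_1(Y)\to\Zp$ be its Kummer character. Let $K_F=\Qp e_0\oplus\Qp e_1$, with $ge_0=e_0$ and $ge_1=e_1+\kappa_F(g)e_0$. Then $\theta(e_0)=0$ and $\theta(e_1)=\pm e_0\otimes\mathrm d\log F$.
\end{enumerate}
Property (S1) expresses that $\theta_V$ is a functorial map of sheaves on $Y$, and (S2) follows from the local description. The local description also gives (S3) for the coordinate on the one-dimensional torus, and the general case follows by pullback along $F$.

\begin{lemma}\label{lem:bound}
There is an integer $c\geqslant0$ with the following property. For every representation $V$ of $\pi_1(\bD)$ with a small lattice $V^+$, every path $\gamma$ and every $i$, the operator $p^c\theta_V(\gamma,\partial/\partial z_i)$ preserves $V^+\hot\calO_\bfC$.
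\end{lemma}

\begin{proof}
For a single pair $(V,V^+)$ such an integer exists, because $\theta_V$ is continuous and $\bD$ is quasi-compact. Suppose that for each $j$ there is a pair $(V_j,V_j^+)$ for which $c=j$ fails. The $p$-adic completion of $\bigoplus_jV_j^+$ is a small lattice in a Banach representation that has every $V_j$ as a direct summand. By (S1), no integer works for this pair, a contradiction.
\end{proof}

\subsection{Triviality on a smaller polydisc}

\begin{theorem}\label{thm:disc}
Let $V$ be a norm-continuous representation of $\pi_1(\bD)$ such that $\theta_V(\gamma,v)=0$ for all $\gamma$ and $v$. Then $\pi_1(\bD(r))$ acts trivially on $V$ for some $r>0$.
\end{theorem}

The next lemma gains one power of $p$ at a very small cost in the radius.

\begin{lemma}\label{lem:step}
Let $V$ be as in Theorem \ref{thm:disc}, let $V^+$ be a lattice, and let $n\geqslant c+5$. Put $\varepsilon_n=3p^{c+5-n}$. If $\pi_1(\bD)$ preserves $V^+$ and acts trivially on $V^+/p^n$, then $\pi_1(\bD(|p|^{\varepsilon_n}))$ acts trivially on $V^+/p^{n+1}$.
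\end{lemma}

\begin{proof}
Fix $x\in V^+$ and a continuous linear form $\lambda:V^+\to\Zp$, and put
\[
a(g)=p^{-n}\lambda((g-1)x)\in\Zp .
\]
Such forms separate the elements of $V^+/p$. So it is enough to show that $a\equiv0\bmod p$ on the smaller fundamental group.

Since $gh-1=(g-1)+(h-1)+(g-1)(h-1)$, the reduction of $a$ modulo $p^n$ is a continuous homomorphism. As $\operatorname{Pic}(\bD)=0$, Kummer theory gives a unit $F$ on $\bD$ with $F(0)=1$ and
\begin{equation}\label{eq:kummer}
a\equiv\kappa_F\pmod{p^n}.
\end{equation}
Note that $|F|=1$ on $\bD$. In $W=V\oplus K_F$ put $w=x+e_1$, and define a linear form $\mu$ on $W$ by
\[
\mu(w)=0,\qquad \mu(u+be_0)=\lambda(u)-p^nb\qquad(u\in V,\ b\in\Qp).
\]
Consider
\[
\Lambda_1=\{u+be_0:\ u\in p^{n-1}V^+,\ b\in p^{-1}\Zp,\ \mu(u+be_0)\in p^{2n-2}\Zp\},
\qquad \Lambda=\Lambda_1\oplus\Zp w .
\]
The module $\Lambda_1$ is bounded and contains $p^{2n-2}V^+$ and $p^{n-2}e_0$, so $\Lambda$ is a lattice in $W$.

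We claim that $\Lambda$ is small. First, $(g-1)\Lambda_1\subset p^{2n-1}V^+\subset p\Lambda_1$. Second, the vector
\[
p^{-1}(g-1)w=p^{-1}(g-1)x+p^{-1}\kappa_F(g)e_0
\]
lies in $\Lambda_1$. Indeed, $\mu$ sends it to $p^{n-1}(a(g)-\kappa_F(g))$, which belongs to $p^{2n-1}\Zp$ by \eqref{eq:kummer}. This proves the claim.

Write $\partial_i=\partial/\partial z_i$. By (S3) and the hypothesis on $V$, we have $\theta_W(\partial_i)w=\pm(\partial_iF/F)e_0$. By Lemma \ref{lem:bound}, the value of this vector at any $\bfC$-point lies in $p^{-c}\Lambda\hot\calO_\bfC$. Since $\mu(\Lambda)\subset p^{2n-2}\Zp$ and $\mu(e_0)=-p^n$, we obtain
\[
|\partial_iF|\leqslant|p|^{m}\ \text{ on }\bD,\qquad m=n-2-c\geqslant 3 .
\]
Write $F=1+\sum_{\alpha\neq0}b_\alpha z^\alpha$. Then $|b_\alpha|\leqslant1$ and $|\alpha_ib_\alpha|\leqslant|p|^m$ for all $\alpha$ and $i$.

If $\sum_i\alpha_i\leqslant p^{m-3}$, some nonzero $\alpha_i$ has valuation at most $m-3$, so $|b_\alpha|\leqslant|p|^3$. If $\sum_i\alpha_i>p^{m-3}=3/\varepsilon_n$, then $|z^\alpha|\leqslant|p|^3$ on $\bD(|p|^{\varepsilon_n})$. Thus $|F-1|\leqslant|p|^3$ on this polydisc, and the binomial series gives a $p$-th root of $F$ there. Hence $\kappa_F\equiv0\bmod p$ on its fundamental group, and so is $a$.
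\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Put $n_0=c+5$. By norm-continuity and \eqref{eq:split}, there is a radius $r_{n_0}$ such that $\pi_1(\bD(r_{n_0}))$ acts trivially on $V^+/p^{n_0}$. Define $r_{n+1}=r_n|p|^{\varepsilon_n}$. Each $\bD(r_n)$ is isomorphic to $\bD$, so Lemma \ref{lem:step} shows inductively that $\pi_1(\bD(r_n))$ acts trivially on $V^+/p^n$. The series $\sum\varepsilon_n$ converges, so $\inf_nr_n>0$. Any $r\leqslant\inf_nr_n$ has the required property.
\end{proof}

\section{A Sen Theorem for Nonlinear Actions}\label{sec:nonlinear}

In this section, $A^+$ is a $p$-torsion-free quotient of $\Zp\langle x_1,\dots,x_N\rangle$ and $A=A^+[1/p]$. We allow $A$ to be singular or non-reduced. Let $Z\subset\Zp^N$ be the set of $\Zp$-algebra maps $A^+\to\Zp$. For $y\in Z$, let $T_yZ\subset\Qp^N$ be the space of continuous derivations $A\to\Qp$ at $y$, with the norm $|t|=\max_i|t(x_i)|$. The chain rule gives
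\begin{equation}\label{eq:chain}
|t(a)|\leqslant|t|\qquad(a\in A^+).
\end{equation}
The value at $y$ of a continuous derivation $\xi$ of $A$ is $\xi(y)=y\circ\xi\in T_yZ$.

An action of a profinite group $G$ on the $\Zp$-algebra $A^+$ is \emph{continuous} if, for each $k$, the subgroup $G_k$ acting trivially on $A^+/p^k$ is open. Then $G$ acts on $Z$ on the right, by $yg=y\circ g$. For $g\in G_2$ the series $\partial_g=\log g$ converges in $p^2\End(A^+)$, and $g^\tau=\exp(\tau\partial_g)$ for $\tau\in\Zp$. Differentiating at $\tau=0$ shows that $\partial_g$ is a derivation.

\subsection{Orbits are analytic manifolds}

\begin{lemma}\label{lem:orbit}
Let a profinite group $G$ act continuously on $A^+$, and let $y\in Z$.
\begin{enumerate}
\item The orbit $yG$ is an analytic submanifold of $\Zp^N$. Its tangent space at $y$ is spanned by the vectors $\partial_g(y)$ with $g\in G_2$.
\item For large $j$, the set $B=yG\cap(y+p^j\Zp^N)$ has coordinates $u:B\cong\Zp^e$ with the following properties. Restriction of functions maps $A^+$ to $R^+=\Zp\langle u\rangle$, and an open subgroup of $G$ preserves $B$ and acts continuously on $R^+$.
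\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T$ be the span of the vectors $\partial_g(y)$, and choose a projection $\pi:\Qp^N\to T$ of norm at most $1$. We first show that $\pi$ is injective on $yG_2$.

Take $y'=yh$ and $y''=y'g$ with $g,h\in G_2$. The $i$-th coordinate of $y''-y'$ is $\sum_{l\geqslant1}\partial_g(y')(\partial_g^{l-1}x_i)/l!$. For $l\geqslant2$ we have $\partial_g^{l-1}x_i/l!\in pA^+$, so \eqref{eq:chain} gives
\[
|y''-y'-\partial_g(y')|\leqslant|p|\,|\partial_g(y')| .
\]
Moreover $\partial_g(y')=t\circ h$ with $t=\partial_{hgh^{-1}}(y)\in T$, and $|t\circ h-t|\leqslant|p|^2|t|$ by \eqref{eq:chain}. Hence $|y''-y'-t|\leqslant|p||t|$. It follows that $|\pi(y''-y')|=|t|=|y''-y'|$, which proves injectivity.

Choose $g_1,\dots,g_e\in G_2$ such that the $\partial_{g_i}(y)$ form a basis of $T$. The analytic map
\[
\Phi:\Zp^e\longrightarrow \Zp^N,\qquad \tau\longmapsto yg_1^{\tau_1}\cdots g_e^{\tau_e},
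\]
takes values in the compact set $yG_2$, and $\pi\circ\Phi$ is a local isomorphism at $0$. By injectivity of $\pi$, every point of $yG_2$ near $y$ equals $\Phi(\tau)$ for a unique small $\tau$. Since $yG_2$ is open in $yG$, this proves (1).

(2) By (1), the orbit is given near $y$ as a graph $\{y+t+\phi(t)\}$. Here $t\in T$ is small, and $\phi$ is a convergent power series with values in $\ker\pi$ that vanishes to second order. Identify $T\cap\Zp^N$ with $\Zp^e$ and put $t=p^ju$. For large $j$, the set $B$ is parametrized by
\[
x(u)=y+p^ju+\phi(p^ju)\in\Zp\langle u\rangle^N .
\]
If $g\in G_{j+k}$ with $k\geqslant1$, then $g$ preserves $B$ and $x(u)g-x(u)\in p^{j+k}\Zp\langle u\rangle^N$. Applying $p^{-j}\pi$ shows that $g$ acts on $u$ by a substitution congruent to the identity modulo $p^k$. Since an element of $\Zp\langle u\rangle$ is determined by its values on $\Zp^e$, these substitutions define the required action.
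\end{proof}

\subsection{The tangent space of a local monodromy orbit}

Put $\Pi_r=\pi_1(\bD(r))$. Let $U$ be a profinite group, and suppose that $\Pi_1\times U$ acts continuously on $A^+$. In the application, $U$ will act by conjugation.

The representation $A$ of $\Pi_1$ is norm-continuous. By (S1) and (S2), applied to the multiplication map, each $\theta_A(\gamma,v)$ is a derivation of $A_\bfC$. Fix $y\in Z$ and put
\[
M_r=y(\Pi_r\times U),\qquad
\frakh_r=T_y(yU)+\hull\bigl\{\theta_A(\gamma,v)(y)\bigr\}\subset T_yZ ,
\]
where $\gamma$ runs through the paths in $\bD(r)$ and $v$ through the tangent vectors at their endpoints.

\begin{theorem}\label{thm:nonlinear}
For every $r\leqslant1$ there is an $r'\leqslant r$ with $T_yM_{r'}\subset\frakh_r\subset T_yM_r$. Consequently $T_yM_r=\frakh_r$ for all sufficiently small $r$.
\end{theorem}

\begin{proof}
Both families of subspaces shrink as $r$ decreases, so they are eventually constant. It therefore suffices to prove the two inclusions. Fix $r$ and put $G=\Pi_r\times U$.

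\emph{Step 1: vector fields on the orbit.} For a continuous $\Qp$-linear form $\ell:\bfC\to\Qp$, the map $(1\otimes\ell)\circ\theta_A(\gamma,v)|_A$ is a derivation of $A$. Call it a \emph{component} of $\theta_A(\gamma,v)$. Let $\frakd$ be the set of all components, for all paths in $\bD(r)$, together with the derivations $\partial_h$ for $h\in U_2$. By the Hahn--Banach theorem over $\Qp$ and Lemma \ref{lem:orbit}(1), the values of $\frakd$ at $y$ span $\frakh_r$.

By (S1), conjugation by $\Pi_r$ permutes the components, and $U$ commutes with them. The derivations $\partial_h$ commute with $\Pi_r$ and are permuted by $U$. So $G$ normalizes $\frakd$, and the values of $\frakd$ span a space of dimension $q=\dim\frakh_r$ at every point of $M_r$.

Let $B\subset M_r$ and $R=R^+[1/p]$ be as in Lemma \ref{lem:orbit}(2), with an action of an open subgroup $G'=\Pi'\times U'$. The map $A\to R$ is $G'$-equivariant, so it intertwines $\theta_A$ and $\theta_R$. It also commutes with $\partial_h=p^{-l}\log h^{p^l}$, where $l$ is large. Thus every element of $\frakd$ induces a derivation of $R$. In particular $\frakh_r\subset T_yB=T_yM_r$.

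\emph{Step 2: integrability.} Choose $\xi_1,\dots,\xi_q\in\frakd$ with independent values at $y$. After shrinking $B$, they form part of a basis of the free $R$-module $\Der(R)$ of continuous derivations. Put $\calH=\sum_iR\xi_i$. The image of any $\xi\in\frakd$ in the free module $\Der(R)/\calH$ vanishes at all points of $B$ by Step 1, so it is zero. Hence $\calH=R\frakd$, and this is a closed $G'$-stable subspace of $\Der(R)$.

The representation $\Der(R)$ of $\Pi'$ is norm-continuous. Applying (S1) and (S2) to the evaluation map $\Der(R)\hot R\to R$ shows that its Sen operator is $[\theta_R(\gamma,v),-]$. By (S1), this operator preserves $\calH_\bfC$. Applying $1\otimes\ell$, we get $[\xi,\calH]\subset\calH$ for every component $\xi$. The same holds for $\xi=\partial_h$, since
\[
[\partial_h,\eta]=\lim_{l\to\infty}p^{-l}\bigl(h^{p^l}\eta h^{-p^l}-\eta\bigr).
\]
Therefore $[\xi_i,\xi_j]\in\calH$ for all $i,j$. The Frobenius theorem holds for analytic manifolds over $\Qp$ \cite[\S9.3]{Bou}. After shrinking $B$ and $G'$ again, it gives functions $w_1,\dots,w_{e-q}\in R$ that are killed by $\frakd$ and have independent differentials at $y$. By a dimension count,
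\begin{equation}\label{eq:integrals}
\frakh_r=\bigcap_i\ker\bigl(\mathrm dw_i:T_yB\to\Qp\bigr).
\end{equation}

\emph{Step 3: the first integrals are invariant.} Let $W\subset R$ be the common kernel of $\frakd$. It is closed and $G'$-stable, so it is a norm-continuous representation of $\Pi'$. The maps $1\otimes\ell$ separate the elements of $R_\bfC$, so all the operators $\theta_W(\gamma,v)$ vanish. By \eqref{eq:split} and Theorem \ref{thm:disc}, there is an $r'\leqslant r$ such that $\Pi_{r'}$ maps into $\Pi'$ and acts trivially on $W$.

An open subgroup $U''\subset U'$ also acts trivially on $W$, because $h=\exp\partial_h$ on $R$ for $h$ close to $1$. So the $w_i$ are constant on $y(\Pi_{r'}\times U'')$, which is open in $M_{r'}$. Now \eqref{eq:integrals} gives $T_yM_{r'}\subset\frakh_r$.
\end{proof}

\section{Lift-Independence and Local Monodromy}\label{sec:family}

We return to the data $f:\calX\to S$, $s$, $X$ and $L$ of the introduction. We identify the Sen vector fields on the representation variety with the variation map, and then apply Theorem \ref{thm:nonlinear}.

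\subsection{The variation map}

Let $\nu:X_{\proet}\to X_{\et}$ be the projection. The Sen operator of $L$ is a map $\theta_L:T_X\to\nu_*(\EEnd L\otimes\hO)$. We define $\var_L$ as the composite
\[
\rH^1(X,T_X)\longrightarrow\rH^1_{\et}\bigl(X,\nu_*(\EEnd L\otimes\hO)\bigr)
\longrightarrow\rH^1_{\proet}(X,\EEnd L\otimes\hO)\cong\rH^1_{\et}(X,\EEnd L)\otimes\bfC .
\]
The last isomorphism is the primitive comparison theorem \cite[Theorem 5.1]{Sch}.

\begin{lemma}\label{lem:var}
Let $(E,\theta)$ be the Higgs bundle of $L\otimes\hO$ for any lifting. Then $\var_L$ is $\rH^1(\theta)$ followed by an injective map.
\end{lemma}

\begin{proof}
Let $\mathcal B\subset\EEnd(E)$ be the $\calO_X$-algebra generated by the image of $T_X$. In Heuer's construction \cite[\S\S4--5]{Heu25}, one has $L\otimes\hO\cong\nu^*E\otimes_{\nu^*\mathcal B}\mathcal L$ for an invertible $\nu^*\mathcal B$-module $\mathcal L$, and the Sen operator is $\theta\otimes1$ up to a universal sign. An endomorphism of $L\otimes\hO$ over an \'etale open commutes with the Sen operator, so it is $\nu^*\mathcal B$-linear. Hence $\nu_*(\EEnd L\otimes\hO)=\EEnd(E,\theta)$, and the first arrow above is $\pm\rH^1(\theta)$. The second arrow is injective by the Leray spectral sequence.
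\end{proof}

\subsection{Sen vector fields on the representation variety}\label{ss:rep}

Replacing $S$ by an \'etale neighborhood of $s$ does not change the small polydiscs $D_r$. So we may assume that $f$ has a section. Put $\Delta=\pi_1(X)$. By \cite[X.1.4, XIII.4.3 and XIII.4.4]{SGA1} and GAGA over an affinoid base,
\[
\pi_1(\calX)=\Delta\rtimes\pi_1(S),\qquad \pi_1(f^{-1}(D_r))=\Delta\rtimes\Pi_r .
\]
Write the monodromy of $L$ as $\rho:\Delta\to\GL_n(\Zp)$, and choose topological generators $\delta_1,\dots,\delta_m$ of $\Delta$. There are finitely many continuous homomorphisms $\Delta\to\GL_n(\mathbb F_p)$. After passing to a finite \'etale cover of $S$, we may thus assume that $\pi_1(S)$ fixes $\rho\bmod p$.

On $p$-adically complete and $p$-torsion-free $\Zp$-algebras, consider the functor of continuous representations of $\Delta$ that are congruent to $\rho$ modulo $p$. It is represented by a ring $A^+$ as in Section \ref{sec:nonlinear}. To see this, send $\delta_i$ to $\rho(\delta_i)+px_i$, where $x_i$ is a matrix of variables. Modulo $p^k$ these matrices generate a finite group, because a finitely generated nilpotent torsion group is finite. So they define a continuous representation of the free profinite group over $\Zp\langle x\rangle$. We obtain $A^+$ by imposing the relations of $\Delta$ and killing the $p$-torsion.

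Let $\rho^u$ be the universal representation and $U=1+pM_n(\Zp)$. The formulas
\[
g(\rho^u(\delta))=\rho^u(g\delta g^{-1}),\qquad h(\rho^u(\delta))=h^{-1}\rho^u(\delta)h\qquad(g\in\pi_1(S),\ h\in U)
\]
define an action of $\pi_1(S)\times U$ on $A^+$. It is continuous because $\rho^u\bmod p^k$ has open kernel for every $k$. At the point $\rho\in Z$, the space $T_\rho Z$ consists of the continuous cocycles of $\Delta$ with values in $\EEnd L$, and $T_\rho(\rho U)$ consists of the coboundaries. By Lemma \ref{lem:orbit}, $M_r=\rho(\Pi_r\times U)$ is a manifold. The space of the introduction is
\[
\frakt(L)=T_\rho M_r/T_\rho(\rho U)\subset\rH^1(\Delta,\EEnd L)=\rH^1_{\et}(X,\EEnd L)\qquad(r\text{ small}).
\]

\begin{proposition}\label{prop:formula}
For every path $\gamma$ in $D_r$ and every $v\in T_{s_\gamma}S$, the cohomology class of $\theta_A(\gamma,v)(\rho)$ equals $\pm\var_{L_\gamma}(\KS(v))$.
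\end{proposition}

\begin{proof}
Let $\delta g\in\Delta\rtimes\Pi_r$ act on $\bV=A^n$ by $x\mapsto\rho^u(\delta)g(x)$. This is a norm-continuous representation of $\pi_1(f^{-1}(D_r))$, and the multiplication $f^*A\hot\bV\to\bV$ is equivariant. Restrict its Sen operator to the fiber $X'=\calX_{s_\gamma}$, keeping the directions transverse to $X'$. The path $\gamma$ trivializes $f^*A$ on $X'$ and identifies $\bV|_{X'}$ with $\rho^u$. Evaluation at $\rho$ then gives a map $\mathrm{ev}:\bV|_{X'}\to L_\gamma$.

Put $t=\theta_A(\gamma,v)(\rho)$. Base change along $A\to\bfC[\epsilon]/\epsilon^2$, $a\mapsto a(\rho)+t(a)\epsilon$, gives an extension of $L_\gamma\otimes\bfC$ by itself with class $[t]$. Tensoring over $\bfC$ with $\hO$, we obtain
\begin{equation}\label{eq:ext}
0\longrightarrow L_\gamma\otimes\hO\xrightarrow{\ \epsilon\ }\bV|_{X'}\otimes_A\hO[\epsilon]/\epsilon^2\longrightarrow L_\gamma\otimes\hO\longrightarrow0 .
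\end{equation}
The class of \eqref{eq:ext} corresponds to $[t]$ under the primitive comparison isomorphism. We compute it with local splittings.

Choose an open cover $\{X'_i\}$ of $X'$ and sections $w_i$ of $T_\calX|_{X'_i}$ that lift $v$. The cocycle $(w_j-w_i)$ represents $\KS(v)$. On $X_i'$ put $\varphi_i=\mathrm{ev}\circ\theta_\bV(w_i)$. By (S2) and compatibility with pullback along $f$,
\[
\varphi_i(ax)=a(\rho)\varphi_i(x)+t(a)\,\mathrm{ev}(x)
\]
for $a\in A$ and local sections $x$ of $\bV|_{X'}$. This identity shows that
\[
\sigma_i\bigl(x\otimes(b+b'\epsilon)\bigr)=b\,\varphi_i(x)+b'\,\mathrm{ev}(x)
\]
is well defined on the middle term of \eqref{eq:ext}. It is a retraction of the map $\epsilon$ over $X_i'$.

The vector field $w_j-w_i$ is tangent to $X'$. Compatibility with pullback to $X'$ and functoriality for $\mathrm{ev}$ give
\[
\varphi_j-\varphi_i=\theta_{L_\gamma}(w_j-w_i)\circ\mathrm{ev}.
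\]
Thus $\sigma_j-\sigma_i$ induces the endomorphism $\theta_{L_\gamma}(w_j-w_i)$ of $L_\gamma\otimes\hO$. Up to sign, this \v Cech cocycle represents the class of \eqref{eq:ext}. By definition it also represents $\var_{L_\gamma}(\KS(v))$.
\end{proof}

\subsection{The orbit formula and the theorem of the fixed part}

\begin{theorem}\label{thm:main}
For all sufficiently small $r$, the space $\frakt(L)$ is the hull of the union of the spaces $\mathrm{Var}(\gamma)$, taken over the paths $\gamma$ in $D_r$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:nonlinear} at $y=\rho$ and divide by the coboundaries. Proposition \ref{prop:formula} identifies $\frakh_r/T_\rho(\rho U)$ with the stated hull.
\end{proof}

\begin{theorem}\label{thm:fixed}
The following conditions are equivalent.
\begin{enumerate}
\item For some $r$, we have $\mathrm{Var}(\gamma)=0$ for every path $\gamma$ in $D_r$.
\item For some $r$, the group $\Pi_r$ fixes the isomorphism class of $L$.
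\end{enumerate}
If $L$ is semisimple, they are also equivalent to:
\begin{enumerate}
\item[(3)] For some $r$, $L$ extends to a $\Qp$-local system on $f^{-1}(D_r)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main}, condition (1) says that $\frakt(L)=0$. In that case the submanifold $\rho U$ of $M_r$ has full dimension for small $r$, so it is open. Then $\{g\in\Pi_r:\rho g\in\rho U\}$ is an open subgroup, and \eqref{eq:split} gives (2).

Conversely, (2) implies that $M_r$ lies in the conjugation orbit of $\rho$ under the algebraic group $\GL_n$. This orbit is a smooth locally closed subvariety whose tangent space consists of the coboundaries. Hence $\frakt(L)=0$.

Since $\pi_1(f^{-1}(D_r))=\Delta\rtimes\Pi_r$, condition (3) implies (2). Finally, assume (2) and let $L$ be semisimple. The $\Qp$-span $\mathcal A$ of $\rho(\Delta)$ is a semisimple algebra. By (2), the rule $\alpha(g)\rho(\delta)=\rho(g\delta g^{-1})$ defines a continuous homomorphism $\alpha:\Pi_r\to\Aut(\mathcal A)$.

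Let $\mathbf G$ be the derived group of the reductive group $\mathcal A^\times$. All derivations of $\mathcal A$ are inner, so conjugation $\mathbf G\to\Aut(\mathcal A)$ is an isomorphism on Lie algebras. Therefore any small enough compact open subgroup $J\subset\mathbf G(\Qp)$ maps isomorphically onto an open subgroup of $\Aut(\mathcal A)$. By \eqref{eq:split}, after shrinking $r$ the map $\alpha$ lifts uniquely to a continuous homomorphism
\begin{equation}\label{eq:beta}
\beta:\Pi_r\longrightarrow J\subset\GL_n(\Qp).
\end{equation}
Then $\delta g\mapsto\rho(\delta)\beta(g)$ is a representation of $\Delta\rtimes\Pi_r$ that extends $\rho$.
\end{proof}

\subsection{When one fiber is enough}

\begin{definition}\label{def:generic}
The point $s$ is \emph{generic} if the following hold.
\begin{enumerate}
\item The morphism $f$ descends to a morphism $\calX_0\to S_0$ over a complete algebraically closed subfield $\bfC_0\subset\bfC$.
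\item There are \'etale coordinates $z_1,\dots,z_d$ at $s$, defined over $\bfC_0$, such that the values $z_i(s)$ lie in $\calO_\bfC$ and their residues are algebraically independent over the residue field of $\bfC_0$.
\end{enumerate}
A curve of genus $g\geqslant 2$ is \emph{generic} if it is the fiber at a generic point of the universal curve over an \'etale chart of $\mathcal M_g$.
\end{definition}

\begin{theorem}\label{thm:generic}
\mbox{}
\begin{enumerate}
\item If $s$ is generic, then $\frakt(L)=\hull\bigl(\var_L(\KS(T_sS))\bigr)$ for every $L$.
\item For any $s$ and $L$ and any small polydisc $D=D_r$, the equality $\frakt(L_\gamma)=\hull\mathrm{Var}(\gamma)$ holds for all $\gamma$ in a dense open subset of $\widetilde D(\bfC)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\lambda$ be a $\Qp$-linear form on $\rH^1_{\et}(X,\EEnd L)$. Choose a linear combination $a\in A$ of the coordinates such that $t(a)=\lambda([t])$ for all $t\in T_\rho Z$. Evaluating $\theta_A(a)$ at $\rho$ gives a section $\omega_\lambda$ of $\hO\otimes\Omega^1$ on $\widetilde D$, which depends linearly on $\lambda$.

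Let $|\widetilde D|$ be the inverse limit of the Berkovich spaces of the pointed connected finite \'etale covers of $D$. It is compact and connected. For $x\in|\widetilde D|$, put
\[
N(x)=\{\lambda:\omega_\lambda(x)=0\}.
\]
By Proposition \ref{prop:formula}, $N(\gamma)$ is the annihilator of $\hull\mathrm{Var}(\gamma)$ for every path $\gamma$. In view of Theorem \ref{thm:main}, the desired equality holds at $\gamma$ as soon as $N$ is constant on the universal cover, based at $\gamma$, of a small polydisc around $s_\gamma$.

(1) The point $s$ lies over the generic point of $S_0$, and $\pi_1(S)=\pi_1(S_0)$. So the replacements of \S\ref{ss:rep} can be made over $\bfC_0$. By (S2), $\omega_\lambda$ is then pulled back from the tower of finite \'etale covers $S_i\to S_0$. Thus $N(x)$ depends only on the images of $x$ in the Berkovich spaces of the $S_i$ over $\bfC_0$.

Take $r<1$ in the coordinates $z_j-z_j(s)$. Every point of $D_r$ induces the Gauss norm on $\bfC_0[z_1,\dots,z_d]$. Only finitely many points of the Berkovich space of $S_i$ lie over this norm, so the connected space $|\widetilde D_r|$ maps to just one of them. Hence $N$ is constant.

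(2) The set $\{(x,\lambda):\omega_\lambda(x)=0\}$ is closed, and Grassmannians over $\Qp$ are compact. So $\dim N$ is upper semicontinuous, and it is locally constant on a dense open subset $\Sigma\subset|\widetilde D|$. On $\Sigma$, the map $N$ to the Grassmannians has closed graph and is therefore continuous. Its target is totally disconnected, so $N$ is constant on connected subsets of $\Sigma$.

If a path $\gamma$ lies in $\Sigma$, then by \eqref{eq:split} the universal cover of a small polydisc around $s_\gamma$ maps into $\Sigma$. So $N$ is constant on it. Finally, the paths are dense in $|\widetilde D|$, so those in $\Sigma$ form a dense open subset of $\widetilde D(\bfC)$.
\end{proof}

For the universal deformation of a curve, the Kodaira--Spencer map is bijective. The last assertion of Theorem \ref{intro:generic} therefore follows from Theorem \ref{thm:generic}(1), Theorems \ref{thm:main} and \ref{thm:fixed}, Lemma \ref{lem:var} and Theorem \ref{thm:PY}.

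\section{Lift-Independent Gauss--Manin Local Systems Have Finite Orbits}\label{sec:global}

In this section we prove Theorem \ref{intro:global}. We begin with the two results that connect the $p$-adic and the complex sides.

\begin{theorem}[{Liu--Zhu \cite[Theorems 1.5 and 3.9]{LZ}}]\label{thm:LZ}
Let $Y$ be a geometrically connected smooth rigid space over a finite extension of $\Qp$. A $\Qp$-local system $\mathbb L$ on $Y$ whose stalk at one classical point is de Rham is a de Rham local system. The vector bundle $D_{\dR}(\mathbb L)$ carries an integrable connection and a Griffiths transverse filtration by subbundles, and its formation commutes with pullback.
\end{theorem}

\begin{theorem}[{Esnault--Kerz \cite[Theorem 1.1]{EK}}]\label{thm:EK}
Let $f:\calX\to S$ be a smooth projective morphism with connected fibers between connected quasi-projective complex manifolds, and assume that $f$ has a section. Let $H$ be a polarized variation of $\bQ$-Hodge structure on $\calX_s$ that admits a $\mathbb Z$-lattice. The following conditions are equivalent.
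\begin{enumerate}
\item[(a)] The orbit of the local system $H$ under $\pi_1(S,s)$ is finite.
\item[(b)] After a finite \'etale cover of $S$, $H$ extends to a polarized variation on $\calX$ that admits a $\mathbb Z$-lattice.
\item[(c)] $H$ extends to a polarized variation above a contractible open neighborhood of $s$.
\item[(d)] The Hodge filtration of $H$ extends to a relatively Griffiths transverse filtration by subbundles of the isomonodromic extension of $H$ to the formal completion of $\calX$ along $\calX_s$.
\end{enumerate}
\end{theorem}

Let $k\subset\bC$ be finitely generated over $\bQ$. Let $f:\calX\to S$ be a smooth projective morphism with geometrically connected fibers between smooth geometrically connected $k$-varieties. Let $s\in S(k)$, and let $h:Y\to\calX_s$ be smooth and projective. Embed $k$ into a finite extension $K$ of $\Qp$, and take $\bfC=\bC_p$. Put $H=R^ih_*\bQ$ on $\calX_s(\bC)$ and $H_p=R^ih_*\Qp$ on $\calX_{s,\bfC}$.

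\begin{theorem}\label{thm:global}
The local system $H_p$ satisfies the conditions of Theorem \ref{thm:fixed} if and only if $H$ satisfies \textup{(a)}, and if and only if $H$ satisfies \textup{(c)}.
\end{theorem}

\begin{proof}
The fundamental group of a connected \'etale neighborhood of $s$ has finite index image in $\pi_1(S(\bC),s)$. So none of the three conditions changes if we replace $S$ by such a neighborhood. After finite extensions of $k$ and $K$, we may thus assume that $S$ is affine and that $f$ has a section. Then Theorem \ref{thm:EK} applies, and (a) is equivalent to (c).

Suppose that (a) holds. By (b), $H$ extends with a $\mathbb Z$-lattice after a finite \'etale cover of $S$. The $p$-adic completion of this extension is an \'etale local system. \'Etale fundamental groups in characteristic $0$ do not change under extensions of algebraically closed fields, so we obtain an extension of $H_p$ over $\bfC$. The cover splits near $s$, which gives condition (3) of Theorem \ref{thm:fixed}.

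Conversely, suppose that $H_p$ satisfies the conditions of Theorem \ref{thm:fixed}. It is semisimple by Deligne's theorem \cite[4.2.6]{Del}, and its monodromy $\rho$ extends to $\pi_1(\calX_{s,K})=\Delta\rtimes G_K$. Choose coordinates over $K$ and take $r\in|K^\times|$, so that $D_r$ has a model $D_{r,K}$ with fundamental group $\Pi_r\rtimes G_K$.

We use the notation of the proof of Theorem \ref{thm:fixed}. The compact group $\rho(G_K)$ normalizes $\mathcal A$ and $\mathbf G$, so we can choose $J$ to be normalized by it. For $\sigma\in G_K$ and $g\in\Pi_r$, the two elements $\beta(\sigma g\sigma^{-1})$ and $\rho(\sigma)\beta(g)\rho(\sigma)^{-1}$ of $J$ induce the same automorphism of $\mathcal A$. They are therefore equal. Hence
\[
\delta g\sigma\longmapsto\rho(\delta)\beta(g)\rho(\sigma)
\]
is a continuous representation of $\Delta\rtimes(\Pi_r\rtimes G_K)$. It defines a local system $\mathbb L$ on $f^{-1}(D_{r,K})$ whose restriction to $\calX_{s,K}$ is $R^ih_*\Qp$.

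By \cite[Theorem 8.8]{Sch}, this restriction is de Rham, and its filtered flat bundle is the Gauss--Manin bundle of $h$ with its Hodge filtration. By Theorem \ref{thm:LZ}, $D_{\dR}(\mathbb L)$ extends this filtered flat bundle to $f^{-1}(D_{r,K})$.

Now complete along $\calX_{s,K}$. Rigid GAGA on the infinitesimal neighborhoods gives a filtered flat bundle on the formal completion of the scheme $\calX_K$. Extend scalars along a $k$-embedding $K\to\bC$. In characteristic $0$, a bundle with integrable connection on this formal completion is determined by its restriction to the fiber. So the underlying flat bundle is the formal isomonodromic extension of $H$, and its filtration verifies (d). Theorem \ref{thm:EK} now gives (a).
\end{proof}

\end{document}
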